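\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bH}{\mathbf H}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
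\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\crea}{cr}
\DeclareMathOperator{\anni}{an}

\title{Heegner--Drinfeld cycles and the structure of Tate--Shafarevich groups in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve of arbitrary conductor over a global function field of odd characteristic. For all but finitely many primes $\ell$ we attach an integral $\ell$-adic class to the Heegner--Drinfeld cycle with $r$ legs and compute its divisibility exactly. As $r$ varies, these divisibilities give the Selmer corank and all elementary divisors of the $\ell$-primary Tate--Shafarevich group modulo its divisible part. This is the analogue, in every rank, of the index conjecture of Gross and Zagier and of Kolyvagin's structure theorem. The key step is to prove that the classes do not all vanish modulo $\ell$.
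\end{abstract}

\maketitle

\section{Introduction}

Gross and Zagier \cite{GZ} computed the height of a Heegner point, and were led to conjecture that its index in the Mordell--Weil group is essentially the square root of the order of the Tate--Shafarevich group. Kolyvagin \cite{Kol} showed that classes derived from Heegner points encode the structure of that group. Over function fields, Yun and Zhang \cite{YZ1,YZ2} extended the height formula to central derivatives of any order $r$. The Heegner point is replaced by the Heegner--Drinfeld cycle on a moduli space of $\mathrm{PGL}_2$-shtukas with $r$ legs. Bieker \cite{Bie} recently removed the assumption that the level is square-free.

These formulae are meant to shed light on the Birch and Swinnerton-Dyer conjecture in rank greater than one. A self-intersection number, however, only returns a Taylor coefficient of the $L$-function. It does not separate the regulator from the order of the Tate--Shafarevich group, and it says nothing about the structure of that group.

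In this paper we show that the cycles themselves carry this information. We prove an index formula and a structure theorem with no restriction on the rank. The number of legs plays the role of the number of auxiliary primes in Kolyvagin's theory.

\subsection{Statement of the main results}

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $k=\F_q$, of characteristic $p\neq2$. Let $E/F$ be a non-isotrivial elliptic curve, with conductor $\Sigma$. The divisor $\Sigma$ need not be reduced. We fix a double cover $\nu\colon X'\to X$ by a smooth geometrically connected curve, with function field $F'$ and involution $\sigma$, and assume the Heegner hypothesis
\begin{equation}\label{eq:heegner}
\text{every point of $\Sigma$ splits in $X'$.}
\end{equation}
For a place $x$ we write $q_x=q^{\deg x}$. We call a prime $\ell\nmid 6p$ \emph{good} if
\begin{itemize}
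\item $\Gal(F^{\mathrm{sep}}/\bar kF)$ acts on $E[\ell]$ through all of $\mathrm{SL}_2(\F_\ell)$, and
\item for every $x\in\Sigma$ we have $\ell\nmid q_x-1$, and also $\ell\nmid\operatorname{ord}_xj(E)$ if the reduction at $x$ is multiplicative.
\end{itemize}
All but finitely many primes are good, by Igusa's theorem \cite{Igu}. We fix a good prime $\ell$ throughout.

Let $\cV=T_\ell E$, viewed as a lisse sheaf away from $\Sigma$, and put $M=H^1(X'_{\bar k},j_*\cV)$, where $j$ is the inclusion of the locus of good reduction. This is a free $\Z_\ell$-module whose rank $n$ is the degree of $L(E/F',s)$. For each even $r\geq0$, the Heegner--Drinfeld cycle with $r$ legs and level $\Gamma_0(\Sigma)$ has a class
\[
z_r\in M^{\otimes r},
\]
defined up to a unit in Definition~\ref{def:classes}. It is normalized by taking the newform of $E$ to be integral and non-zero modulo $\ell$. We write $\ind(z)$ for the largest $m$ such that $z$ is divisible by $\ell^m$.

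The Selmer group has the form
\[
\Sel_{\ell^\infty}(E/F')\cong(\Q_\ell/\Z_\ell)^{r_0}\oplus\bigoplus_{i\geq1}(\Z/\ell^{d_i})^2,\qquad d_1\geq d_2\geq\dots\geq0 .
\]
The second summand is the quotient $\Sha_\ell$ of $\Sha(E/F')[\ell^\infty]$ by its maximal divisible subgroup. The corank $r_0$ is even, and $r_0+2\#\{i:d_i>0\}\leq n$.

\begin{theorem}\label{thm:main}
Let $0\leq r\leq n$ be even. Then $z_r=0$ if $r<r_0$, and
\begin{equation}\label{eq:main}
\ind(z_r)=\sum_{i>j}d_i\qquad\text{if } r=r_0+2j,\ j\geq0 .
\end{equation}
\end{theorem}

Thus $r_0$ is the least number of legs for which the class is non-zero, and $d_j$ is the drop in divisibility from $r_0+2j-2$ to $r_0+2j$ legs. The first non-zero class, and the first class that is non-zero modulo $\ell$, can be identified. For a free module $N$ with basis $e_1,\dots,e_r$, let $\det N\subset N^{\otimes r}$ be the line spanned by $\sum_\pi\operatorname{sgn}(\pi)e_{\pi(1)}\otimes\dots\otimes e_{\pi(r)}$. We regard $S_\ell=\varprojlim_m\Sel_{\ell^m}(E/F')$ as a submodule of $M$, and $\Sel_\ell(E/F')$ as a subspace of $M/\ell$ (Lemma~\ref{lem:selmer}).

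\begin{theorem}\label{thm:index}
\leavevmode
\begin{enumerate}
\item The class $z_{r_0}$ lies in $\det S_\ell$, and
\[
[\det S_\ell:\Z_\ell\, z_{r_0}]^2=\#\Sha_\ell .
\]
\item Let $s=\dim_{\F_\ell}\Sel_\ell(E/F')$. Then $z_r\equiv0 \bmod \ell$ for $r<s$, and $z_s\bmod\ell$ generates $\det\Sel_\ell(E/F')$.
\end{enumerate}
\end{theorem}

For example, suppose that $z_r\neq0$ and that $E(F')$ contains $r$ independent points. Then $r=r_0$, the group $\Sha(E/F')[\ell^\infty]$ is finite, and its order is the square of the index of $z_r$ in $\det(E(F')\otimes\Z_\ell)$.

\subsubsection{The curve over $F$}
The cycles also separate $E$ from its twist, so that odd ranks over $F$ are covered too. Let $E^+=E$ and let $E^-$ be its twist by $F'$. Define $r^\pm$ and $d_i^\pm$ from $\Sel_{\ell^\infty}(E^\pm/F)$ as above. Let $M^\pm$ be the eigenspaces of $\sigma$ on $M$, and let $n^\pm$ be their ranks. For $a+b$ even, let $z_{a,b}$ be the component of $z_{a+b}$ in $(M^+)^{\otimes a}\otimes(M^-)^{\otimes b}$.

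\begin{theorem}\label{thm:pm}
Let $a\leq n^+$ and $b\leq n^-$. Then $z_{a,b}\neq0$ if and only if $a=r^++2i$ and $b=r^-+2j$ with integers $i,j\geq0$. In that case
\[
\ind(z_{a,b})=\sum_{m>i}d^+_m+\sum_{m>j}d^-_m .
\]
\end{theorem}

\subsubsection{Comparison with earlier work}
With rational coefficients, Yun and Zhang \cite[\S1.3.1]{YZ2} announced that the first non-zero class spans the determinant of the Selmer group. Their announcement concerns square-free level and assumes an expected description of the cohomology of shtukas; see also \cite{LoW}. The two relations between the classes $z_r$ that we use (Theorem~\ref{thm:relations}) come from that unpublished work. They are recorded by Liu and Wang \cite[\S3.3]{LW}, who show that over a field of characteristic zero they characterize, up to a scalar, a twisted trace on a Clifford algebra. Wang \cite{Wang} connects this formalism with Rankin--Selberg cycles at hyperspecial level. We claim neither the rational statement nor the form of the relations as our own. What is new here is the integral theory, and above all the fact that the undetermined scalar is an $\ell$-adic unit.

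Structure theorems in terms of auxiliary primes are due to Kolyvagin \cite{Kol}, Kurihara \cite{Kur} and Kim \cite{Kim} over number fields, and to Brown \cite{Bro} for Drinfeld--Heegner points. Theorem~\ref{thm:index}(2) is a counterpart of W.~Zhang's indivisibility theorem \cite{Zha}.

Our results fall short of the Birch and Swinnerton-Dyer conjecture. We do not prove that the divisible part of $\Sha$ vanishes, nor that $r_0$ equals the analytic rank. We also say nothing about the finitely many primes that are not good.

\subsection{Overview and proof strategy}

Section~\ref{sec:analysis} concerns the case of no legs. We show that the product of the toric periods against $\psi$ and $\psi^{-1}$ is a unit times $L(E/F',\psi,1)$, for suitable ring class characters $\psi$ of $\ell$-power order. We then construct such a character with $L(E/F',\psi,1)\neq0$.

In Section~\ref{sec:shtukas} we prove three identities between cycles. The main one holds because exchanging two legs is an Atiyah flop, whose exceptional locus meets the Heegner--Drinfeld cycle in the cycle with two fewer legs.

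In Section~\ref{sec:cohomology} we determine the part of the integral cohomology of shtukas that belongs to $E$, and define the classes $z_r$. The identities show that the coordinates of the $z_r$ are Pfaffians, multiplied by a single constant $\gamma$. The analogous constant for the twist $\psi$ is visible with no legs and is a unit. A congruence between the two systems of classes then shows that $\gamma$ is a unit. The idea of passing to a congruent character at which the bottom class survives is used for Heegner points in \cite{BCGS}. There it relies on the anticyclotomic $\Z_\ell$-extension, which does not exist in our setting.

\section{Automorphic forms, $L$-functions and Selmer groups}\label{sec:analysis}

We set up the lattices in which the classes will lie, and prove the two facts about central values that we need, Proposition~\ref{prop:waldspurger} and Theorem~\ref{thm:twist}.

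Let $G=\mathrm{PGL}_2$, and let $R\subset X$ be the branch locus of $\nu$. We write $O$ for the ring of integers of a finite extension of $\Q_\ell$, and $\lambda$ for its maximal ideal. The notation $x\sim y$ means that $x$ is an $\ell$-adic unit times $y$. For an open $U\subset X$ we put $U'=\nu^{-1}(U)$. A bar denotes base change to $\bar k$, and $\Fr$ is the geometric Frobenius. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_\ell$.

\subsection{Ring class characters}

\begin{definition}
A place $v\notin\Sigma$ of $F$ is \emph{admissible} if it splits in $F'$, if $q_v\equiv1\bmod\ell$, and if $\Frob_v$ acts on $E[\ell]$ as $-1$. A character $\psi\colon \A_{F'}^\times/F'^\times\A_F^\times\to O^\times$ is \emph{admissible} if it has $\ell$-power order and ramifies only above admissible places. Its \emph{conductor} is the sum of the places above which it ramifies.
\end{definition}

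We view $\psi$ as a Galois character and as a rank one sheaf. Note that $\psi\circ\sigma=\psi^{-1}$ and $\psi\equiv1\bmod\lambda$.

Let $c$ be a sum of distinct admissible places. Let $X_c$ be the nodal curve obtained from $X'$ by gluing the two points above each $v\in c$, and put $\Bun_{T,c}=\Pic_{X_c}/\Pic_X$. An admissible character of conductor at most $c$ is a character of the finite Picard groupoid $\Bun_{T,c}(k)$, whose automorphism groups have order at most $2$. By \eqref{eq:heegner} we can write $\nu^*\Sigma=\Sigma'+\sigma\Sigma'$ with $\Sigma'$ and $\sigma\Sigma'$ disjoint. As in \cite{YZ2,Bie} we obtain a map to the stack of $G$-bundles with $\Gamma_0(\Sigma)$-level structure,
\[
\theta\colon\Bun_{T,c}\to\Bun_G(\Sigma),\qquad\cL\mapsto\bigl(\nu_*\cL\supset\nu_*\cL(-\Sigma')\bigr).
\]

\subsection{Quadratic lattices and Selmer groups}\label{sec:lattices}

Let $\psi$ be admissible of conductor $c$, and put $\cV_\psi=\cV\otimes\psi$. Let $U$ be a dense open subset of $X-\Sigma-c$. It is affine, since $\Sigma\neq0$. The sheaf $\cV_\psi/\lambda$ is geometrically irreducible of rank two. Hence the cohomology of $\cV_\psi$ on $\bar U'$, with or without compact support, is concentrated in degree one, is free, and commutes with reduction modulo $\lambda$. The Weil pairing makes $H^1(\bar U',\cV_\psi)$ dual to $H^1_c(\bar U',\cV_{\psi^{-1}})$. The lattice
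\[
M_\psi=\operatorname{im}\bigl(H^1_c(\bar U',\cV_{\psi^{-1}})\to H^1(\bar U',\cV_{\psi^{-1}})\bigr)=H^1(\bar X',j_*\cV_{\psi^{-1}})
\]
does not depend on $U$, and it equals $M$ when $\psi=1$ and $O=\Z_\ell$. By Deligne \cite{Del}, $M_\psi\otimes\Q$ is the weight zero part of $H^1(\bar U',\cV_{\psi^{-1}})\otimes\Q$, and the other weights are positive.

Choose a trivialization of $\psi\otimes\sigma^*\psi$. It is $\sigma$-invariant, as one sees modulo $\lambda$. Therefore
\[
B(m,m')=\int_{\bar X'}m\cup\sigma^*m'
\]
is a symmetric $\Fr$-invariant form $M_\psi\times M_\psi\to O$ with non-zero discriminant. There is an orthogonal decomposition $M_\psi=M_\psi^{(1)}\oplus M_\psi^{(2)}$ in which $\Fr-1$ is topologically nilpotent on the first summand and invertible on the second.

\begin{lemma}\label{lem:lattice}
\leavevmode
\begin{enumerate}
\item The form $B$ is unimodular on $M^{(1)}_\psi$. It is unimodular on all of $M$.
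\item We have $\det(1-\Fr\mid M_\psi)=L(E/F',\psi,1)=L(E/F',\psi^{-1},1)$. The rank $s(\psi)$ of $M_\psi^{\Fr=1}$ is even, and equals $s(\psi^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $U=X-\Sigma-c$. The dual lattice $M_\psi^\vee$ is the saturation of $M_\psi$ in $H^1(\bar U',\cV_{\psi^{-1}})$. So $M_\psi^\vee/M_\psi$ embeds into the torsion of $\bigoplus_x(\cV_{\psi^{-1}})_{I_x}(-1)$, where $x$ runs through $\bar X'-\bar U'$ and $I_x$ is the inertia group. Above $\Sigma$ these coinvariants are torsion-free, because $\ell$ is good. Above $v\in c$, the operator $\Fr^{\deg v}$ is congruent to $-1$ on them. Hence $\Fr-1$ is invertible on $M^\vee_\psi/M_\psi$, and this quotient vanishes if $c=0$.

(2) The first equality is Grothendieck's formula, and $\sigma^*$ exchanges $\psi$ and $\psi^{-1}$. As $\Fr$ is orthogonal, $(-1)^{s(\psi)}=\det(-\Fr)$ is the sign of the functional equation. Let $\eta$ be the quadratic character of $F'/F$. At each place $v$, either $v$ splits in $F'$ or $E$ has good reduction, so the local root number is $\eta_v(-1)$. The product of these is $1$.
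\end{proof}

\begin{lemma}\label{lem:selmer}
There is a $\sigma$-equivariant isomorphism $\Sel_{\ell^\infty}(E/F')\cong(M\otimes\Q_\ell/\Z_\ell)^{\Fr=1}$. Hence $S_\ell=M^{\Fr=1}$ and $\Sel_\ell(E/F')=(M/\ell)^{\Fr=1}$, and the Pontryagin dual of $\Sel_{\ell^\infty}(E^\pm/F)$ is $M^\pm/(\Fr-1)M^\pm$.
\end{lemma}

\begin{proof}
Since $\ell\neq p$, the Selmer group consists of the everywhere locally trivial classes in $H^1(F',E[\ell^\infty])$. Let $w$ be a place of $F'$. As $\cV_{I_w}$ is torsion-free, $E[\ell^\infty]^{I_w}$ is divisible. The operator $\Frob_w-1$ has finite kernel on it, and so is surjective. Thus locally trivial means unramified, and the Selmer group is $H^1(X',j_*E[\ell^\infty])$. Moreover $j_*E[\ell^\infty]=j_*\cV\otimes\Q_\ell/\Z_\ell$, whose geometric cohomology is $M\otimes\Q_\ell/\Z_\ell$ in degree one and vanishes otherwise. This gives the isomorphism. The remaining claims follow from $E(F')[\ell]=0$ and the self-duality of $M$.
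\end{proof}

\subsection{Period integrals and $L$-functions}

Let $\pi$ be the cuspidal representation of $G(\A_F)$ attached to $E$. Let $f\colon\Bun_G(\Sigma)(k)\to\Z_{(\ell)}$ be its newform, scaled to be non-zero modulo $\ell$. For $v\notin\Sigma$ the Hecke operator $h_v$ of degree $q_v+1$ acts on $f$ by $a_v=q_v+1-\#E(k(v))$. For $\psi$ admissible of conductor $c$, put
\[
P(\psi)=\sum_{\cL\in\Bun_{T,c}(k)}\psi(\cL)f(\theta(\cL)).
\]

\begin{proposition}\label{prop:waldspurger}
We have $P(\psi)P(\psi^{-1})\sim L(E/F',\psi,1)$.
\end{proposition}

\begin{proof}
We may ignore roots of unity and powers of $2$ and $\sqrt p$. The Whittaker-normalized newform has values in $\Z[1/p,\zeta_p]$, by its Fourier expansion, which is a finite sum at each point. Conversely, the first Whittaker coefficient of $f$ is an average over a finite $p$-group and so is $\ell$-integral. Hence the two forms differ by a unit, and we may take $f$ to be Whittaker-normalized.

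Let $W_v$ be the normalized new Whittaker function of $\pi_v$, for an unramified additive character $e_v$. Put
\[
m_v(g)=\int_{F_v^\times}W_v(\operatorname{diag}(y,1)g)\,\overline{W_v(\operatorname{diag}(y,1))}\,d^\times y,\qquad\operatorname{vol}(\cO_v^\times)=1 .
\]
By the Rankin--Selberg method, the Petersson norm for the Tamagawa measure is
\[
\langle f,f\rangle\sim\frac{L(1,\pi,\mathrm{Ad})}{\zeta_F(2)}\prod_v\frac{\zeta_v(2)\,m_v(1)}{\zeta_v(1)L(1,\pi_v,\mathrm{Ad})}.
\]
Let $T$ be the torus $F'^\times/F^\times$. Give $\cO_{F',v}^\times/\cO_v^\times\subset T(F_v)$ volume one, and give $T(\A_F)$ the product measure. Waldspurger's formula over function fields \cite{CW,Qiu} states that for $g\in G(\A_F)$
\[
\frac{\bigl|\int_{[T]}f(tg)\psi(t)\,dt\bigr|^2}{\langle f,f\rangle}\sim\frac{\zeta_F(2)L(\frac12,\pi,\psi)}{L(1,\pi,\mathrm{Ad})}\prod_v\frac{L(1,\eta_v)L(1,\pi_v,\mathrm{Ad})}{\zeta_v(2)L(\frac12,\pi_v,\psi_v)}\cdot\frac{J_v}{m_v(1)},
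\]
where $J_v=\int_{T(F_v)}m_v(g_v^{-1}tg_v)\psi_v(t)\,dt$ and $L(\frac12,\pi,\psi)=L(E/F',\psi,1)$. Take $g$ to represent $\theta(\cO_{X_c})$. Then $P(\psi)$ is $\prod_{v\in c}(q_v-1)$ times the toric integral, up to a power of $2$. So
\[
P(\psi)P(\psi^{-1})\sim L(E/F',\psi,1)\prod_{v\in c}(q_v-1)^2\prod_v\beta_v,\qquad\beta_v=\frac{L(1,\eta_v)\,J_v}{\zeta_v(1)L(\frac12,\pi_v,\psi_v)} .
\]
The local integrals are standard (compare \cite{CST}), and we recall their values.

If $v\notin c$ is split, including the case $v\in\Sigma$, then $J_v$ is the squared absolute value of the zeta integral of $W_v$ against an unramified character. It equals $L(\frac12,\pi_v,\psi_v)$, so $\beta_v=1$.

If $v\in c$, then $g_v$ is unipotent with upper right entry $\varpi_v^{-1}$, and
\[
J_v=\Bigl|\int_{F_v^\times}W_v(\operatorname{diag}(y,1))\,e_v(y/\varpi_v)\,\psi_v(y)\,d^\times y\Bigr|^2=\frac{q_v}{(q_v-1)^2},
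\]
because only the units contribute and they give a Gauss sum. Here $L(\frac12,\pi_v,\psi_v)=1$, so $(q_v-1)^2\beta_v=q_v$.

If $v$ is not split, then $\pi_v$ is unramified, $m_v(1)=(1+q_v^{-1})L(1,\pi_v,\mathrm{Ad})$, and $\psi_v=1$ because $\psi$ has odd order. For inert $v$ we have $J_v=m_v(1)$ and $L(1,\pi_v,\mathrm{Ad})=\zeta_v(1)L(\frac12,\pi_v,\psi_v)$. For $v\in R$ we have
\[
J_v=m_v(1)\Bigl(1+\frac{a_v}{q_v+1}\Bigr)=\zeta_v(1)L(\tfrac12,\pi_v).
\]
In both cases $\beta_v=1$.
\end{proof}

\subsection{A non-vanishing twist}

\begin{theorem}\label{thm:twist}
There is an admissible character $\psi$ with $L(E/F',\psi,1)\neq0$.
\end{theorem}

The Galois cohomology of $E[\ell]$ vanishes at admissible places, so one cannot shrink the Selmer group by changing local conditions there. We use instead a tame height pairing in the sense of Mazur and Tate \cite{MT}, which we compute directly on cocycles.

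\begin{proof}
Let $S$ be a finite $\sigma$-stable set of places of $F'$ containing those above $\Sigma$. Let $\Gamma=\Gamma_S$ be the fundamental group of $X'-S$, let $\bar\Gamma$ be its geometric subgroup, and let $\bar\Gamma'$ be the closed commutator subgroup of $\bar\Gamma$. Since $\ell\geq5$, the image of $\bar\Gamma$ on $\cV$ is the perfect group $\mathrm{SL}_2(\Z_\ell)$. Hence the set
\[
\Omega=\{g\in\bar\Gamma' : g\text{ acts on $\cV$ as }-1\}
\]
is not empty.

\emph{Step 1: cyclic ring class extensions.}
Let $g\in\Omega$ and $m\geq1$. The element $g$ fixes the finite extension of $F'$ generated by $\mu_{\ell^m}$ and the $\ell^m$-th roots of all $u\in F'^\times$ whose divisor is divisible by $\ell^m$ outside $S$. By Chebotarev's theorem there are places $w\notin S$, lying over a split place $v$ of $F$, with $\Frob_w$ arbitrarily close to $g$. If it is close enough, then $v$ is admissible, $q_v\equiv1\bmod\ell^m$, and every such $u$ is an $\ell^m$-th power at $w$. The last property says that $k(w)^\times/\ell^m\cong\Z/\ell^m$ injects into the $S$-ray class group of conductor $w$ modulo $\ell^m$. So there is an id\`ele class character $\kappa_0$ with values in $\Z/\ell^m$ that is totally ramified at $w$, unramified elsewhere, and trivial at all places of $S$.

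Put $\kappa=\kappa_0-\kappa_0\circ\sigma$. This character is trivial on $\A_F^\times$ and at $S$, is totally ramified at $w$ and $\sigma w$, and is unramified elsewhere. In particular there exist ramified admissible characters.

Choose a ramified admissible character $\chi$ for which $s=s(\chi)$ is minimal. We must show that $s=0$. Suppose not. Then $s\geq2$ by Lemma~\ref{lem:lattice}. Enlarge $S$ to contain the ramification of $\chi$, and put $W=\cV_\chi$ and $W^*=\cV_{\chi^{-1}}=\Hom(W,O(1))$. By Section~\ref{sec:lattices}, $H^1(\Gamma,W)$ has rank $s$.

\emph{Step 2: there is $\delta\in O-\{0\}$ such that $\kappa\cup\delta a=0$ in $H^2(\Gamma_v,W/\ell^m)$, for all $a\in H^1(\Gamma,W)$ and all $(m,w,\kappa)$ as in Step 1.}
Here $\Gamma_v=\Gamma_{S\cup\{w,\sigma w\}}$. Let $\Lambda=O[\Z/\ell^m]$, a reduced local ring on which $\Gamma_v$ acts through $\kappa$. The complex $R\Gamma(\Gamma_v,W\otimes\Lambda)$ is perfect. Its reduction to the residue field has cohomology only in degrees $1$ and $2$, and has Euler characteristic zero. So it is represented by a square matrix $d\colon\Lambda^N\to\Lambda^N$.

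Since $v$ is admissible, $R\Gamma(\Gamma_v,W)=R\Gamma(\Gamma,W)$. We may therefore choose bases in which the augmentation of $d$ is $\operatorname{diag}(\delta_1,\dots,\delta_{N-s},0,\dots,0)$. The product $\delta=\prod\delta_i$ generates the Fitting ideal of the torsion of $H^2(\Gamma,W)$, so up to a unit it is independent of $(m,w,\kappa)$.

For each character $\psi$ of $\Z/\ell^m$, the character $\chi\cdot(\psi\circ\kappa)$ is ramified and admissible. By minimality, $\psi(d)$ has corank at least $s$. Hence all minors of $d$ of size $N-s+1$ vanish. For $i>N-s$, Cramer's rule applied to the first $N-s$ rows and the columns $1,\dots,N-s,i$ now gives an element of $\ker d$ whose augmentation is $\delta$ times the $i$-th basis vector. Thus every class $\delta a$ lifts to $H^1(\Gamma_v,W\otimes\Lambda)$. In particular it lifts to $W\otimes\Lambda/I^2$, where $I$ is the augmentation ideal. The obstruction to such a lift is $\pm\kappa\cup\delta a$, which proves the claim.

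\emph{Step 3: a reciprocity law.}
Fix a lift $\tilde\sigma\in\Gal(F^{\mathrm{sep}}/\bar kF)$ of $\sigma$. The formula $a^\sigma(g)=\tilde\sigma^{-1}a(\tilde\sigma g\tilde\sigma^{-1})$ exchanges cocycles with values in $W$ and in $W^*$. As $s\geq2$, we can choose $a\in H^1(\Gamma,W)$ and $b\in H^1(\Gamma,W^*)$ such that $a$ and $b^\sigma$ are linearly independent. Then so are $a^\sigma$ and $b$.

The local groups $H^1(F'_u,W^*)$ are finite, so after scaling $b$ we may assume that it is trivial at all $u\in S$. Let
\[
0\to O(1)\to\widetilde W\to W\to0
\]
be the extension defined by $b$. The class $b\cup a\in H^2(\Gamma,O(1))$ is locally trivial, so it lies in the finite group $\Pic(X'-S)\otimes O$. After scaling $a$, we may thus assume that $a$ is divisible by $\delta$ and lifts to a cocycle $e\colon\Gamma\to\widetilde W$.

Suppose $g\in\Gamma$ acts as $1$ on $O(1)/\lambda$ and as $-1$ on $W/\lambda$. There is then a unique $g$-equivariant retraction $p_g\colon\widetilde W\to O(1)$. Put $h(g)=p_g(e(g))$. This is a continuous function of $g$. We claim that
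\begin{equation}\label{eq:h}
h(g)=h(\tilde\sigma g\tilde\sigma^{-1})\qquad\text{for all }g\in\Omega .
\end{equation}
Take $(m,w,\kappa)$ as in Step 1 for $g$. By Step 2, the class $\kappa\cup e\in H^2(\Gamma_v,\widetilde W/\ell^m)$ comes from a class $\beta\in H^2(\Gamma_v,O(1)/\ell^m)$. At each $u\in S\cup\{w,\sigma w\}$ the extension has a local retraction $p_u$, and so $\beta_u=\kappa\cup p_ue$. This vanishes for $u\in S$, where $\kappa$ is trivial. Since the local invariants of $\beta$ add up to zero,
\[
\inv_w(\kappa\cup p_we)+\inv_{\sigma w}(\kappa\cup p_{\sigma w}e)=0 .
\]
The class $p_we$ is unramified, with value $h(\Frob_w)$ at Frobenius. Identify the tame inertia modulo $\ell^m$ at $w$, and at $\sigma w$, with $\mu_{\ell^m}$. Then $\kappa$ restricts to an isomorphism $\iota\colon\mu_{\ell^m}\to\Z/\ell^m$ at $w$ and to $-\iota$ at $\sigma w$. By the formula for the tame symbol, the sum above is
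\[
\pm\iota\bigl(h(\Frob_w)-h(\tilde\sigma\Frob_w\tilde\sigma^{-1})\bigr).
\]
Letting $m$ grow and $\Frob_w$ tend to $g$ gives \eqref{eq:h}.

\emph{Step 4: the contradiction.}
Let $\Gamma_1\subset\bar\Gamma$ be the common kernel of $\cV$ and $\chi$. For $g_1,g_2\in\Gamma_1$ the commutator $[g_1,g_2]$ acts trivially on $\widetilde W$, and
\[
e([g_1,g_2])=\langle b(g_1),a(g_2)\rangle-\langle b(g_2),a(g_1)\rangle\in O(1),
\]
where $\langle\,,\rangle$ is the Weil pairing. If $g\in\Omega$, then $g[g_1,g_2]\in\Omega$ and $h(g[g_1,g_2])=h(g)+e([g_1,g_2])$. So \eqref{eq:h} implies
\begin{equation}\label{eq:bilinear}
\langle b(g_1),a(g_2)\rangle-\langle b(g_2),a(g_1)\rangle=\langle b^\sigma(g_1),a^\sigma(g_2)\rangle-\langle b^\sigma(g_2),a^\sigma(g_1)\rangle .
\end{equation}

Now invert $\ell$. Restriction from $\Gamma$ to $\Gamma_1$ is injective on $H^1$ with values in $W$ or $W^*$. Indeed, there are no $\bar\Gamma$-invariants, and $\bar\Gamma/\Gamma_1$ has a central element acting as $-1$. The $\bar\Gamma$-modules $W$ and $W^*$ are absolutely irreducible. They are not isomorphic, since their determinants are $\chi^{\pm2}$ and $\chi$ is ramified of odd order. By the choice of $a$ and $b$, the image of the $\bar\Gamma$-equivariant homomorphism
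\[
(a,b^\sigma,b,a^\sigma)\colon\Gamma_1\to W\oplus W\oplus W^*\oplus W^*
\]
therefore spans the target. The identity \eqref{eq:bilinear} is bilinear in the images of $g_1$ and $g_2$, so it holds for any two vectors of the target. Take the first vector in the third summand and the second vector in the first summand. We find that the Weil pairing is zero, which is absurd.
\end{proof}

\section{Moduli spaces of shtukas and relations between special cycles}\label{sec:shtukas}

We describe the operations on legs that we use, and compute their effect on Heegner--Drinfeld cycles. All legs stay away from $\Sigma$, so the depth of the level plays no role.

\subsection{Shtukas with $\Gamma_0(\Sigma)$-level structure}

Let $r$ be even and let $U\subset X-\Sigma$ be open. The stack $\Sht^r_G$ classifies points $x_1,\dots,x_r$ of $U$ together with a chain
\[
\cE_0\subset\cE_1\subset\dots\subset\cE_r\cong{}^\tau\cE_0
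\]
of rank two bundles with $\Gamma_0(\Sigma)$-level structure, where $\cE_i/\cE_{i-1}$ is a line bundle on the graph of $x_i$. The chain and the last isomorphism are taken modulo twists by line bundles. This is the restriction to $U^r$ of the stack $\Sht^r_G(\Sigma;\emptyset)$ of \cite{Bie}. It is a separated Deligne--Mumford stack, and $\Pi\colon\Sht_G^r\to U^r$ is smooth of relative dimension $r$. Its automorphism groups have order prime to $\ell$, because $\ell\nmid p\prod_{x\in\Sigma}(q_x-1)$.

We put $\cK_r=R\Pi_!O$, regarded as an inductive system over open substacks of finite type. Cohomology with coefficients in $\cK_r$ means the corresponding colimit. For $v\notin U\cup\Sigma$ the operator $h_v$ acts on $\cK_r$ through a finite \'etale correspondence, and commutes with all the morphisms below.

\subsubsection{Partial Frobenius}
Let $\varrho(x_1,\dots,x_r)=(x_2,\dots,x_r,\Fr x_1)$. Sending a chain to $\cE_1\subset\dots\subset\cE_r\subset{}^\tau\cE_1$ defines a morphism $\Sht^r_G\to\varrho^*\Sht^r_G$ over $U^r$. It is a finite flat universal homeomorphism of degree $q$. Pullback along it is an isomorphism $\phi\colon\varrho^*\cK_r\to\cK_r$, and pushforward is $q\phi^{-1}$.

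\subsubsection{Exchanging two legs}
Let $r\geq2$. Let $t$ be the transposition of $x_1$ and $x_2$, and let $\Delta=\{x_1=x_2\}\subset U^r$. Let $D\subset\Sht_G^r$ be the locus where $\cE_2=\cE_0(x_1)$. Forgetting $\cE_1$ makes $D$ a $\PP^1$-bundle over $U\times\Sht^{r-2}_G$. Pullback to $D$ followed by the Gysin map, and restriction to $D$ followed by integration along $\PP^1$, give morphisms
\[
\crea\colon O\boxtimes\cK_{r-2}(-1)[-2]\to\cK_r|_\Delta,\qquad\anni\colon\cK_r|_\Delta\to O\boxtimes\cK_{r-2}(-1)[-2].
\]
Up to normalization these are the creation and annihilation operators of \cite[\S5]{Laf}.

Let $C$ classify a shtuka together with a second bundle $\cE_0\subset\cE_1'\subset\cE_2$ whose successive quotients are supported at $x_2$ and $x_1$. It has projections $p_1\colon C\to\Sht^r_G$ and $p_2\colon C\to t^*\Sht^r_G$, which are isomorphisms away from $\Delta$. Put
\[
\mathbf t=p_{2*}p_1^*\colon\cK_r\to t^*\cK_r .
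\]

\begin{lemma}\label{lem:flop}
Each of $p_1$ and $p_2$ is the blow-up along $D$, which is smooth of codimension two. The exceptional divisor is the fibre square of $D$ over $U\times\Sht^{r-2}_G$. On $\Delta$ we have
\[
\mathbf t=1+\crea\circ\anni,\qquad\anni\circ\crea=-2 .
\]
\end{lemma}

\begin{proof}
Off $D$ the module $\cE_2/\cE_0$ is locally cyclic, so $\cE_1'$ exists and is unique. Near $D$ we may compute on the local model \cite[Theorem 2.20]{Var}. Let $\varpi$ be a local coordinate on $X$. We can write $\cE_0=(\varpi-x_1-Y)\cE_2$, where $Y$ is a $2\times2$ matrix with $\det Y=0$ and $\tr Y=x_2-x_1$. The two intermediate bundles correspond to a line $L\subset\ker Y$ and a line $L'\supset\operatorname{im}Y$.

Up to a smooth factor, the two moduli spaces are thus the two small resolutions of the cone $\det Y=0$. Each is the total space of $\cO(-1)^2$ over $\PP^1$. The space $C$ is the total space of $\cO(-1,-1)$ over $\PP^1\times\PP^1$. This proves the first two assertions.

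The divisor of $\tr Y$ on $C$ is the sum of $\{L=L'\}$ and the exceptional divisor, each with multiplicity one. These two correspondences act as $1$ and as $\crea\circ\anni$. Finally, the fibre $\tr Y=0$ of a small resolution is $T^*\PP^1$, whose zero section has self-intersection $-2$.
\end{proof}

\subsection{Heegner--Drinfeld cycles}

Let $c$ be a sum of distinct admissible places, and suppose that $U$ avoids $\Sigma$, $R$ and $c$. Let $\Sht^r_{T,c}$ classify points $y_1,\dots,y_r$ of $U'$ and an object $\cL$ of $\Bun_{T,c}$ with an isomorphism $\cL(y_1+\dots+y_r)\cong{}^\tau\cL$. By Lang's theorem it is a torsor over $U'^r$ under $\Bun_{T,c}(k)$. In particular it is \'etale over $U^r$. Applying $\theta$ to the chain of the $\cL(y_1+\dots+y_i)$ gives a map to $\Sht_G^r$. For $c=0$ this is the Heegner--Drinfeld cycle of \cite{YZ2,Bie}, restricted to $U'^r$. Their choice of signs $\mu_i$ amounts to applying $\sigma$ to some of the $y_i$.

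Write $Z_r=\Sht^r_{T,c}\otimes\bar k$. We regard the map as a section $\theta_r$ of $\Sht^r_G\times_{U^r}Z_r\to Z_r$. It is finite of codimension $r$, so it has a cycle class
\[
[\theta_r]\in H^{2r}(Z_r,\cK_r(r)).
\]
Here and below we omit pullbacks of sheaves from the notation. Let $\zeta_r^c\in H^{2r}(\bar U'^r,\cK_r(r))$ be the trace of $[\theta_r]$.

The maps $t$ and $\varrho$ lift to $Z_r$: the first exchanges $y_1$ and $y_2$ and fixes $\cL$, and the second replaces $\cL$ by $\cL(y_1)$. Since $y+\sigma y$ is pulled back from $X$, the divisor $\{y_2=\sigma y_1\}$ in $Z_r$ is $\bar U'\times Z_{r-2}$. Let $i$ be its inclusion.

\begin{proposition}\label{prop:cycles}
We have
\begin{enumerate}
\item $\mathbf t[\theta_r]=t^*[\theta_r]+i_*\crea[\theta_{r-2}]$ for $r\geq2$,
\item $\phi(\varrho^*[\theta_r])=q[\theta_r]$ for $r\geq2$,
\item $\zeta_r^{c+v}=(h_v-2)\zeta_r^c$ for every admissible $v\notin c$, if $U$ also avoids $v$.
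\end{enumerate}
\end{proposition}

\begin{proof}
(1) We work over $Z_r$. The section $\theta_r$ meets $D$ exactly where $y_2=\sigma y_1$. The scheme-theoretic preimage of $D$ is this reduced divisor, because $D$ lies over $\Delta$ and $Z_r$ is \'etale over $\bar U^r$. Locally $D$ is cut out by $u=x_1-x_2$ and a second function $u'$, with $\theta_r^*u'=ug$ for some function $g$. By Lemma~\ref{lem:flop}, $C$ is given by $u\xi'=u'\xi$ with $[\xi:\xi']\in\PP^1$. Its pullback along $\theta_r$ is given by
\[
u(\xi'-g\xi)=0 .
\]
This is reduced of the expected dimension. So $p_1^*[\theta_r]$ is the sum of the classes of its two parts.

The first part is the lift of $\theta_r$ given by $\cE_1'=\nu_*\cL(y_2)$, and $p_2$ maps it to $t^*\theta_r$. The second is the $\PP^1$-bundle over $\bar U'\times Z_{r-2}$ on which $\cE_1'$ is arbitrary. Its image under $p_2$ has class $i_*\crea[\theta_{r-2}]$.

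(2) The partial Frobenius carries the section $\theta_r$ to the section $\varrho^*\theta_r$. Hence $q\phi^{-1}[\theta_r]=\varrho^*[\theta_r]$.

(3) Let $w$ and $\sigma w$ lie over $v$. The correspondence $h_v$ sends the shtuka $\nu_*\cL$ to its $q_v+1$ sub-shtukas of colength one at $v$. Two of them are $\nu_*\cL(-w)$ and $\nu_*\cL(-\sigma w)$, and each of these contributes $\zeta^c_r$. The others come from the $q_v-1$ ways of gluing the fibres of $\cL$ at $w$ and $\sigma w$ compatibly with Frobenius. These gluings form the fibre of $\Sht^r_{T,c+v}\to\Sht^r_{T,c}$.
\end{proof}

\section{Integral cohomology and the key relations}\label{sec:cohomology}

We now pass from cycles to tensors, solve the resulting relations, and prove the theorems of the introduction.

\subsection{Finiteness results for cohomology sheaves}

Let $\cH^b_r=R^b\Pi_!O$ on $(X-\Sigma)^r$, and let $H^b_r$ be its geometric generic stalk. Let $\bH=O[h_v:v\notin\Sigma]$, and let $\fp\subset\bH$ be the ideal generated by the elements $h_v-a_v$. We use the following results of Xue \cite[\S5 and \S7]{Xue}, which build on V.~Lafforgue \cite{Laf}.
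\begin{itemize}
\item[(X1)] The $\bH$-module $H^b_r$ is finitely generated.
\item[(X2)] There are commuting partial Frobenius isomorphisms $\phi_i\colon\Fr_i^*\cH^b_r\to\cH^b_r$, where $\Fr_i$ is the Frobenius of the $i$-th coordinate. The Hecke operators extend to an action of $\bH$ on $\cH^b_r$ over all of $(X-\Sigma)^r$ that commutes with the $\phi_i$.
\item[(X3)] On the locus $x_i\in v$ the Eichler--Shimura relation $\phi_i^{2\deg v}-h_v\phi_i^{\deg v}+q_v=0$ holds.
\end{itemize}

Xue works at principal level $\Sigma$. Our sheaves are direct summands of hers, because the group by which we divide has order prime to $\ell$. We have also removed her shift and Tate twist. Thus $\phi_i$ is generically the pullback by the partial Frobenius morphism, after reordering the legs, and (X3) is normalized so that $h_v$ is the sum of the graph of $\phi_i^{\deg v}$ and its transpose. She assumes $\sqrt q\in O$. This is harmless, since each consequence that we draw from (X1)--(X3) can be checked after enlarging $O$.

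Call a point of $X^r$ \emph{horizontal} if each of its coordinates is the generic point of $X$. The next lemma is the integral form of \cite[Propositions 8.31 and 8.32]{Laf} and \cite[\S1]{Xue2}. We include the argument, which is theirs, because those sources use rational coefficients.

\begin{lemma}\label{lem:specialization}
For a horizontal geometric point $x$, every specialization map $(\cH_r^b)_x\to H^b_r$ is bijective.
\end{lemma}

\begin{proof}
We use multi-index notation for partial Frobenii. For any $d\geq1$ the points $\Fr^{-m}(x)$, with $m\in(d\Z_{\geq0})^r$, are Zariski dense. Indeed, their closure is stable under the $\Fr_i^d$, and a proper closed subset with this property contains no horizontal point \cite[Lemme 8.12]{Laf}.

By (X1), $H^b_r$ is generated over $\bH$ by the cohomology of one open substack of finite type. That cohomology is lisse on a dense open set, so specialization is surjective from every point of this set. One such point is of the form $\Fr^{-m}(x)$, and $\phi^m$ transports surjectivity to $x$.

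Let $\alpha\in(\cH_r^b)_x$ specialize to zero. It comes from a constructible term of the inductive system, which is lisse on a dense open subset of the closure of $x$. So $\alpha$ is the image of some $\alpha_0\in(\cH_r^b)_y$, where $y$ is a $\bar k$-point of this closure, lying over places $v_1,\dots,v_r\notin\Sigma$. View $\alpha_0$ as a section over the strict henselization at $y$. It vanishes generically.

Let $d$ be a common multiple of the $\deg v_i$. By (X3), all $\phi^m\alpha_0$ with $m\in(d\Z_{\geq0})^r$ lie in the $\bH$-span of the finitely many $\phi^{m'}\alpha_0$ with $m'_i\in\{0,\deg v_i\}$. These vanish generically too. Hence all $\phi^m\alpha_0$ are supported over one proper closed subset of $X^r$. Choose $m$ such that $\Fr^{-m}(x)$ lies outside it. Then $\phi^m\alpha=0$, so $\alpha=0$.
\end{proof}

\subsection{The part of the cohomology belonging to $E$}

Put $\cT=\cV(-1)$, so that the geometric Frobenius at $v$ has characteristic polynomial $Y^2-a_vY+q_v$ on $\cT$. We extend its scalars to $O$. Let $\langle\,,\rangle\colon\cT\otimes\cT\to O(-1)$ be the Weil pairing. Let $\omega\colon O(-1)\to\cT\otimes\cT$ be the alternating tensor with $\langle\,,\rangle\circ\omega=-2$. Then $1+\omega\circ\langle\,,\rangle$ is the exchange of the two factors.

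The next result is an integral form, for $\mathrm{PGL}_2$, of the theorem of Lafforgue and Zhu \cite{LZ} on elliptic parameters.

\begin{proposition}\label{prop:Phi}
\leavevmode
\begin{enumerate}
\item If $b\neq r$, some element of $1+\fp$ annihilates all stalks of $\cH^b_r$ at horizontal points.
\item For $U$ small enough there are morphisms $\Phi_r\colon\cH^r_r\to\cT^{\boxtimes r}$ on $U^r$ that vanish on $\fp\cH^r_r$ and commute with partial Frobenii and with permutations of the legs. The map $\Phi_0$ is the pairing with $f$, and $\Phi_r\circ\crea=\omega\boxtimes\Phi_{r-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (X1), $N^b_r=H^b_r/\fp H_r^b$ is a finite $O$-module. By Drinfeld's lemma \cite[Lemme 8.2]{Laf} it extends, with its partial Frobenii, to a lisse sheaf $\cN_r^b$ on some $U^r$, and it is a continuous representation of $\pi_1(U)^r$. A morphism to a lisse sheaf on $U^r$ extends uniquely from the generic point. So we have a map $\cH^b_r\to\cN^b_r$ that vanishes on $\fp\cH^b_r$. By Lemma~\ref{lem:specialization} it identifies $\cN^b_r$ with $\cH_r^b/\fp\cH^b_r$ at horizontal points. Its cokernel is constructible, so it is surjective after shrinking $U$.

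By (X3) and Chebotarev's theorem, each factor $\pi_1(U)$ acts on $N^b_r$ through the algebra
\[
\mathcal A=O[\pi_1(U)]/\bigl(g+\det(g\mid\cT)g^{-1}-\tr(g\mid\cT)\bigr).
\]
We claim that the surjection $\mathcal A\to\End_O(\cT)$ is injective (compare \cite{BLR}). The rule $g^*=\det(g\mid\cT)g^{-1}$ defines an anti-involution of $\mathcal A$ with $x+x^*=\tr x$ for all $x$. Let $x$ lie in the kernel. Then $xy=-y^*x^*=y^*x$ for all $y$, and so
\[
xyz=z^*y^*x=z^*xy=xzy .
\]
Thus the kernel annihilates the two-sided ideal generated by commutators. This ideal is stable under $*$ and contains a lift $w$ of $1\in\End_O(\cT)$. So it contains the unit $2=w+w^*$, which proves the claim.

It follows that $N^b_r=\cT^{\otimes r}\otimes P^b_r$ for an $O$-module $P^b_r$. Take stalks at a geometric generic point of the small diagonal. The morphisms $\mathbf t$, $\crea$ and $\anni$ descend to the modules $N^b_r$. The first intertwines the first two factors of $\pi_1(U)^r$ and commutes with the others. The second and third commute with $\phi_1\phi_2,\phi_3,\dots,\phi_r$, so they are equivariant for $\pi_1(U)^{r-1}$, embedded diagonally in the first two factors. Since $O[\pi_1(U)]$ maps onto $\End_O(\cT)$, we can write
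\[
\mathbf t=(1+\omega\circ\langle\,,\rangle)\otimes t',\qquad\crea=\omega\otimes c',\qquad\anni=\langle\,,\rangle\otimes a',
\]
with $t'\in\End(P^b_r)$, $c'\colon P^{b-2}_{r-2}\to P^b_r$ and $a'\colon P^b_r\to P^{b-2}_{r-2}$.

Now apply Lemma~\ref{lem:flop}. On tensors symmetric in the first two factors, $\mathbf t=1+\crea\circ\anni$ gives $t'=1$. On alternating ones it then gives $c'a'=1$. The relation $\anni\circ\crea=-2$ gives $a'c'=1$. Hence
\[
P^b_r\cong P^{b-2}_{r-2}\cong\dots\cong P^{b-r}_0 .
\]
This is zero for $b\neq r$, since $\Sht^0_G$ is the discrete groupoid $\Bun_G(\Sigma)(k)$. Part (1) follows from Nakayama's lemma and Lemma~\ref{lem:specialization}.

For $b=r$ we compose the isomorphism $P^r_r\cong P^0_0$ with the pairing against $f$, and obtain $\Phi_r$. The argument that gave $t'=1$ applies to any two adjacent legs. So $\Phi_r$ commutes with all permutations, and its other properties hold by construction.
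\end{proof}

\subsection{The integral classes}

In this subsection all cohomology groups are colimits over shrinking $U$. The whole algebra $\bH$ then acts on $H^{2r}(Z_r,\cK_r(r))$ and on its Leray spectral sequence. A constructible sheaf that vanishes at all horizontal points vanishes on some $U^r$. So by Proposition~\ref{prop:Phi}(1), only the row $b=r$ of the spectral sequence survives after inverting $1+\fp$. As $1+\fp$ acts trivially on the target of $\Phi_r$, we get a map
\begin{equation}\label{eq:AJ}
H^{2r}(Z_r,\cK_r(r))\to(1+\fp)^{-1}H^r(Z_r,\cH^r_r(r))\xrightarrow{\ \Phi_r\ }H^r(Z_r,\cV^{\boxtimes r}).
\end{equation}

Let $\psi$ be admissible of conductor at most $c$. Consider the direct image of $O$ under $\Sht^r_{T,c}\to U'^r$, and its rank one quotient on which $\Bun_{T,c}(k)$ acts by $\psi$. Over a place $w$ in the $i$-th coordinate, the $\deg(w)$-th power of the $i$-th partial Frobenius is translation by $w$. By Drinfeld's lemma the quotient is therefore $\psi^{\boxtimes r}$, compatibly with partial Frobenii, for the appropriate normalization of the reciprocity map. This isomorphism is unique up to a unit. It commutes with permutations, since these act trivially on both sheaves along the small diagonal.

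\begin{definition}\label{def:classes}
The class
\[
z_r^c(\psi)\in H^r(\bar U'^r,\cV_\psi^{\boxtimes r})=H^1(\bar U',\cV_\psi)^{\otimes r}
\]
is the image of $[\theta_r]$ under \eqref{eq:AJ} and the map to this quotient. We put $z_r=z_r^0(1)$, with $O=\Z_\ell$.
\end{definition}

Up to units, $z_0^c(\psi)$ is the toric period of $f$ against $\psi^{\pm1}$, and $z_r^c(1)$ is the class defined by $\zeta_r^c$. Since $\psi\equiv1\bmod\lambda$, Proposition~\ref{prop:cycles}(3) gives a congruence
\begin{equation}\label{eq:congruence}
z^c_r(\psi)\equiv u\prod_{v\in c}(a_v-2)\cdot z_r\pmod\lambda,\qquad u\in O^\times,
\end{equation}
in $H^1(\bar U',E[\ell]\otimes O/\lambda)^{\otimes r}$.

\begin{theorem}[Key relations]\label{thm:relations}
Pairing with $z^c_r(\psi)$ defines a linear form $\tau_r\colon M_\psi^{\otimes r}\to O$ with the same divisibility as $z^c_r(\psi)$. After multiplying each $\tau_r$ by a suitable unit, we have for all even $r\geq2$
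\begin{align}
\tau_r(m_1,m_2,m_3,\dots,m_r)+\tau_r(m_2,m_1,m_3,\dots,m_r)&=B(m_1,m_2)\,\tau_{r-2}(m_3,\dots,m_r),\label{eq:R1}\\
\tau_r(\Fr m_r,m_1,\dots,m_{r-1})&=-\tau_r(m_1,\dots,m_r).\label{eq:R2}
\end{align}
Moreover $z_r\in M^{\otimes r}$.
\end{theorem}

\begin{proof}
Apply \eqref{eq:AJ} to Proposition~\ref{prop:cycles}(2). The Frobenius on $H^1(\bar U',\cT\otimes\psi)$ is $q$ times the one on $H^1(\bar U',\cV_\psi)$. Moving one class of degree one past the $r-1$ others introduces a sign. So $z_r^c(\psi)$ is fixed by
\[
m_1\otimes\dots\otimes m_r\mapsto-\Fr m_r\otimes m_1\otimes\dots\otimes m_{r-1} .
\]
In particular it is fixed by $\Fr^{\otimes r}$. All weights of $H^1(\bar U',\cV_\psi)$ are non-negative, so the class lies in the $r$-th tensor power of the weight zero part. Hence the form that it defines on the dual lattice $H^1_c(\bar U',\cV_{\psi^{-1}})^{\otimes r}$ factors through the quotient $M_\psi^{\otimes r}$. This proves the first assertion and \eqref{eq:R2}. It also gives $z_r\in M^{\otimes r}$, because $M$ is unimodular.

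Next apply \eqref{eq:AJ} to Proposition~\ref{prop:cycles}(1), and use Proposition~\ref{prop:Phi}(2). The transposition acts on the K\"unneth factors by $m_1\otimes m_2\mapsto-m_2\otimes m_1$. We obtain
\[
z_r^c(\psi)+(12)\,z^c_r(\psi)=u_r\cdot\delta\otimes z^c_{r-2}(\psi),
\]
where $(12)$ exchanges the first two tensor factors and $u_r$ is a unit. Here $\delta\in H^1(\bar U',\cV_\psi)^{\otimes2}$ is the Gysin image of $\omega$ from the graph of $\sigma$, formed with the chosen trivialization of $\psi\otimes\sigma^*\psi$. By the projection formula, $\delta$ pairs with $m_1\otimes m_2$ to $\pm B(m_1,m_2)$. Rescaling $\tau_2,\tau_4,\dots$ in turn gives \eqref{eq:R1}.
\end{proof}

\subsection{Solving the relations}\label{sec:linear}

We solve \eqref{eq:R1} and \eqref{eq:R2} over $O$. For fields of characteristic zero see \cite[\S3.3]{LW}.

Let $N$ be a finite free $O$-module with a symmetric form $B$ and an isometry $\Fr$. Decompose $N=N^{(1)}\oplus N^{(2)}$ as in Section~\ref{sec:lattices}, and assume that $B$ is unimodular on $N^{(1)}$. Fix also an orthogonal $\Fr$-stable decomposition $N=N^+\oplus N^-$, where $N^-=0$ is allowed. Let $(\tau_r)_{r\text{ even}}$ be linear forms on the $N^{\otimes r}$ satisfying \eqref{eq:R1} and \eqref{eq:R2}. Put $\tau_r=0$ for odd $r$.

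Let $I_{a,b}$ be the ideal generated by the values of $\tau_{a'+b'}$ on $(N^+)^{\otimes a'}\otimes(N^-)^{\otimes b'}$, for all $a'\in\{a,a-2,\dots\}$ and $b'\in\{b,b-2,\dots\}$.

\begin{proposition}\label{prop:pfaffian}
We can write
\[
N^\pm/(\Fr-1)N^\pm\cong O^{r^\pm}\oplus\bigoplus_{m\geq1}(O/\delta_m^\pm)^2,
\]
with $\delta^\pm_m\neq0$, $\delta^\pm_{m+1}\mid\delta^\pm_m$, and $\delta_m^\pm=1$ for large $m$. There is $\gamma\in O$ with the following properties.
\begin{enumerate}
\item The values of all the $\tau_r$ generate the ideal $\gamma O$.
\item We have $\tau_0^2\sim\gamma^2\det(1-\Fr\mid N)$.
\item If $a=r^++2i$ and $b=r^-+2j$ with integers $i,j\geq0$, then $I_{a,b}$ is generated by $\gamma\prod_{m>i}\delta^+_m\prod_{m>j}\delta^-_m$. Otherwise $I_{a,b}=0$.
\item Modulo the values of the $\tau_{r'}$ with $r'<r$, the form $\tau_r$ is alternating and vanishes when one argument lies in $(\Fr-1)N$.
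\end{enumerate}
\end{proposition}

\begin{proof}
Using \eqref{eq:R2} for $\tau_r$ and for $\tau_{r-2}$, we can move any two adjacent arguments to the front. So \eqref{eq:R1} holds in every position. Hence the $\tau_r$ define a linear form $\tau$ on the Clifford algebra of $N$, with relations $mm'+m'm=B(m,m')$.

Since $2$ is invertible, we may identify this algebra as a filtered module with $\bigwedge N$ in such a way that
\[
m\cdot x=m\wedge x+\tfrac12\iota_mx,\qquad x\cdot m=(-1)^{\deg x}\bigl(m\wedge x-\tfrac12\iota_mx\bigr).
\]
Here $\iota_m$ is contraction with $B(m,\cdot)$. Relation \eqref{eq:R2} says that $\tau(\Fr m\cdot x)=-\tau(x\cdot m)$ for odd $x$. Equivalently,
\begin{equation}\label{eq:spinor}
\tau\bigl((\Fr-1)m\wedge x\bigr)=-\tfrac12\,\tau\bigl(\iota_{(\Fr+1)m}x\bigr)\qquad\text{for all }m\in N,\ x\in\textstyle\bigwedge N .
\end{equation}
This proves (4).

The ideal $I_{a,b}$ is generated by the values of $\tau$ on the modules $\bigwedge^{a'}N^+\otimes\bigwedge^{b'}N^-$. On $N^{(2)}$ the operator $\Fr-1$ is invertible. So \eqref{eq:spinor} expresses the value of $\tau$ on a monomial with a factor in $N^{(2)}\cap N^\pm$ through values on monomials whose degree in $N^\pm$ is smaller by two. By induction, we may assume for the rest of the proof that $N=N^{(1)}$.

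Then $\Fr+1$ is invertible. The operator $A=2(1-\Fr)(1+\Fr)^{-1}$ is skew-adjoint and has the same image as $\Fr-1$. Equation \eqref{eq:spinor} becomes
\[
\tau(\iota_mx)=\tau(Am\wedge x).
\]
Put the alternating form $B(A\,\cdot,\cdot)$ into normal form on $N^+$ and on $N^-$. This gives a basis $(f_\alpha)$ of $N$, with dual basis $(e_\alpha)$, whose indices are either single or grouped into pairs. For a single index $Af_\alpha=0$. For a pair $\{\alpha,\alpha'\}$ we have $Af_\alpha=\delta e_{\alpha'}$ and $Af_{\alpha'}=-\delta e_\alpha$ for some $\delta\neq0$. This gives the stated form of the cokernels: $N^\pm$ has $r^\pm$ single indices, and its pairs carry the first of the numbers $\delta^\pm_m$, including all that are not units.

Let $J$ be a set of indices, let $e_J$ be the corresponding monomial, and let $\alpha\notin J$. Taking $m=f_\alpha$ and $x=e_\alpha\wedge e_J$ gives
\[
\tau(e_J)=\tau(Af_\alpha\wedge e_\alpha\wedge e_J).
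\]
The right side is zero if $\alpha$ is single or if its partner $\alpha'$ lies in $J$. Otherwise it is $\pm\delta\,\tau(e_{J\cup\{\alpha,\alpha'\}})$.

Let $\gamma$ be the value of $\tau$ on the top monomial. We conclude that $\tau(e_J)=0$ unless the complement of $J$ is a union of pairs. In that case $\tau(e_J)$ is $\pm\gamma$ times the product of the numbers $\delta$ of these pairs. This proves (1). For (3), the smallest valuation is reached by putting into $J$ as many pairs as the degrees allow, starting with those whose $\delta$ is most divisible. For (2), take $J=\emptyset$. Both sides vanish if there is a single index, and otherwise $\det A\sim\prod\delta^2$.
\end{proof}

\subsection{Proof of the main theorems}

By Lemma~\ref{lem:lattice} and Theorem~\ref{thm:relations}, Proposition~\ref{prop:pfaffian} applies to $N=M_\psi$ for every admissible $\psi$, with $c$ its conductor. Let $\gamma(\psi)$ be the resulting constant. By part (1) of the proposition, up to a unit it does not depend on the decomposition $N^+\oplus N^-$.

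\begin{theorem}[Indivisibility]\label{thm:primitive}
There is an even $r$ with $z_r\not\equiv0\bmod\ell$. Equivalently, $\gamma(1)\in\Z_\ell^\times$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:twist} there is an admissible $\psi$, of conductor $c$ say, with $L=L(E/F',\psi,1)\neq0$. Propositions~\ref{prop:waldspurger} and~\ref{prop:pfaffian}(2), with Lemma~\ref{lem:lattice}(2), give
\[
L^2\sim P(\psi)^2P(\psi^{-1})^2\sim\gamma(\psi)^2\,\gamma(\psi^{-1})^2\,L^2 .
\]
Both constants lie in $O$, so $\gamma(\psi)$ is a unit. By Proposition~\ref{prop:pfaffian}(1), some $z^c_r(\psi)$ is non-zero modulo $\lambda$. By \eqref{eq:congruence}, $z_r$ is non-zero modulo $\ell$ for the same $r$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:pm}]
Apply Proposition~\ref{prop:pfaffian} to $M=M^+\oplus M^-$. By Lemma~\ref{lem:selmer}, the numbers $r^\pm$ are the Selmer coranks and $\delta_m^\pm\sim\ell^{d^\pm_m}$.

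The lattices $M^\pm$ are unimodular. So each of them, if non-zero, contains vectors $m,m'$ with $B(m,m')=1$. By \eqref{eq:R1}, a value of $\tau_{r-2}$ is then a sum of two values of $\tau_r$ with two more arguments in that lattice. For $a\leq n^+$ and $b\leq n^-$, the ideal $I_{a,b}$ is therefore generated by the coordinates of $z_{a,b}$ alone. Since $\gamma(1)$ is a unit, Proposition~\ref{prop:pfaffian}(3) is Theorem~\ref{thm:pm}.

The same argument with $N^+=M$ and $N^-=0$ gives Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
We have $\tau_r=0$ for $r<r_0$. By Proposition~\ref{prop:pfaffian}(4), $z_{r_0}$ is an alternating tensor in the $r_0$-th tensor power of the annihilator of $(\Fr-1)M$. This annihilator is $M^{\Fr=1}=S_\ell$, a direct summand of $M$ of rank $r_0$. So $z_{r_0}\in\det S_\ell$. By \eqref{eq:main} its index is $\ell^{\sum d_i}$, whose square is $\#\Sha_\ell$. This proves (1).

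For (2), note that $s=r_0+2\#\{i:d_i>0\}$. By Theorem~\ref{thm:main}, $s$ is the least $r$ with $z_r\not\equiv0\bmod\ell$. Proposition~\ref{prop:pfaffian}(4) shows that $z_s\bmod\ell$ is an alternating tensor on $(M/\ell)^{\Fr=1}=\Sel_\ell(E/F')$. This space has dimension $s$, so $z_s\bmod\ell$ generates its determinant.
\end{proof}

\begin{thebibliography}{BCGS23}

\bibitem[Bie26]{Bie} P.~Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.

\bibitem[BLR91]{BLR} N.~Boston, H.~W.~Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris S\'er. I \textbf{312} (1991), 323--328.

\bibitem[Bro16]{Bro} M.~L.~Brown, \emph{Structure of Tate--Shafarevich groups of elliptic curves over global function fields}, arXiv:1602.02932.

\bibitem[BCGS23]{BCGS} A.~Burungale, F.~Castella, G.~Grossi and C.~Skinner, \emph{Non-vanishing of Kolyvagin systems and Iwasawa theory}, arXiv:2312.09301.

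\bibitem[CST14]{CST} L.~Cai, J.~Shu and Y.~Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, arXiv:1408.1733.

\bibitem[CW16]{CW} C.-Y.~Chuang and F.-T.~Wei, \emph{Waldspurger formula over function fields}, arXiv:1611.02601.

\bibitem[Del80]{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[GZ86]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[Igu59]{Igu} J.~Igusa, \emph{Fibre systems of Jacobian varieties. III}, Amer. J. Math. \textbf{81} (1959), 453--476.

\bibitem[Kim22]{Kim} C.-H.~Kim, \emph{A higher Gross--Zagier formula and the structure of Selmer groups}, arXiv:2203.12161.

\bibitem[Kol91]{Kol} V.~Kolyvagin, \emph{On the structure of Shafarevich--Tate groups}, Algebraic geometry (Chicago, 1989), Lecture Notes in Math. \textbf{1479}, Springer, 1991, 94--121.

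\bibitem[Kur14]{Kur} M.~Kurihara, \emph{The structure of Selmer groups of elliptic curves and modular symbols}, arXiv:1407.2465.

\bibitem[Laf18]{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018), 719--891.

\bibitem[LZ18]{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[LW25]{LW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem[LoW22]{LoW} A.~Logan and J.~Weinstein, \emph{Higher modularity of elliptic curves over function fields}, arXiv:2211.11149.

\bibitem[MT87]{MT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem[Qiu19]{Qiu} C.~Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, arXiv:1903.02092.

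\bibitem[Var04]{Var} Y.~Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. \textbf{10} (2004), 131--166.

\bibitem[Wan25]{Wang} Z.~Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.

\bibitem[Xue20a]{Xue} C.~Xue, \emph{Cohomology with integral coefficients of stacks of shtukas}, arXiv:2001.05805.

\bibitem[Xue20b]{Xue2} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[YZ17]{YZ1} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. \textbf{186} (2017), 767--911.

\bibitem[YZ19]{YZ2} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. \textbf{189} (2019), 393--526.

\bibitem[Zha14]{Zha} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014), 191--253.

\end{thebibliography}

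\end{document}
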